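\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\sT}{\mathsf T}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cond}{\mathrm{cond}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp thresholds for the hardcore model]{Sharp Thresholds for Local Convergence and Reconstruction in the Hardcore Model on the $d$-regular Random Graph}
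\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge3$ we show that the hardcore model on the random $d$-regular graph converges locally to the free Gibbs measure on the tree if and only if the fugacity is at most the condensation threshold. Convergence holds in probability at the threshold itself. Above it, convergence fails even on average, along every subsequence. The threshold equals $14+10\sqrt2$ for cubic graphs, and for large $d$ we find the critical density up to an error $o(\ln^2d/d^2)$. We also show that the reconstruction threshold, on the tree and on the random graph, is $(c_*+o(1))\ln^2d$ for a constant $2.25<c_*\le2.6$ defined by an explicit recursion.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two transitions in the local behaviour of the hardcore model on a random regular graph. At the first, the spin of a typical vertex becomes correlated with the spins on a distant sphere. At the second, the model stops looking locally like its counterpart on the tree. Bhatnagar, Sly and Tetali \cite{BST} gave bounds on both transitions for large degree. We determine the exact range of local convergence in every degree, and the sharp asymptotics of both thresholds.

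The hardcore measure with fugacity $\la>0$ on a finite graph $G$ gives probability $\la^{|\sigma|}/Z_G$ to each independent set, which we identify with its indicator $\sigma\in\{0,1\}^{V(G)}$. Let $G_n$ be the random $d$-regular graph on $n$ vertices, where $d\ge3$ is fixed and $dn$ is even. Define $\al\in(0,\frac12)$ and $p\in(0,1)$ by
\[
\la=\frac{p}{(1-p)^d},\qquad p=\frac{\al}{1-\al}.
\]
All three parameters increase together. The \emph{free measure} $\nu$ on the $d$-regular tree $T_d$ is the following Markov chain. The root is occupied with probability $\al$, the children of an occupied vertex are unoccupied, and each child of an unoccupied vertex is occupied with probability $p$.

The main theorem of \cite{BST} says that, for large $d$, the hardcore measure on $G_n$ converges in probability locally to $\nu$ when $\al<(2\ln d-(3+o(1))\ln\ln d)/d$. The modes of convergence are recalled in Section~\ref{s:lwc}. To describe the full range, let
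\[
\phi(\la)=\lim_n\frac1n\E\ln Z_{G_n},\qquad \Phi(\la)=\lim_n\frac1n\ln\E Z_{G_n}=-\ln(1-\al)-\frac d2\ln(1-p^2).
\]
The fugacities with $\phi=\Phi$ form an interval $(0,\la_\cond]$. This was shown recently by Chen, Wang and Zhang \cite{CWZ}, and we include a proof. We call $\la_\cond$, or the corresponding density $\al_\cond$, the \emph{condensation threshold}.

\begin{maintheorem}\label{t:local}
Let $d\ge3$.
\begin{enumerate}[(a)]
\item If $\la\le\la_\cond$, the hardcore measure on $G_n$ converges in probability locally to $\nu$.
\item If $\la>\la_\cond$, it does not converge locally on average to $\nu$ along any subsequence.
\end{enumerate}
\end{maintheorem}

The next theorem locates the threshold. Let $\al_\FM$ be the first moment bound on the independence ratio, that is, the zero in $(0,\frac12)$ of
\[
s(\al)=\Phi-\al\ln\la=-\al\ln\al+(d-1)(1-\al)\ln(1-\al)-\tfrac d2(1-2\al)\ln(1-2\al).
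\]

\begin{maintheorem}\label{t:cond}
For $d=3$ we have $\al_\cond=\sqrt2-1$ and $\la_\cond=14+10\sqrt2$. As $d\to\infty$,
\[
\al_\cond=\al_\FM-\big(1+2\ln2+o(1)\big)\Big(\frac{2\ln d}{ed}\Big)^2 .
\]
\end{maintheorem}

We turn to the first transition. The tree has \emph{non-reconstruction} if the conditional probability under $\nu$ that the root is occupied, given the spins at depth $k$, tends to $\al$ in probability as $k\to\infty$. There is a threshold $\la_R$ with non-reconstruction below it and reconstruction above it \cite[Proposition 12]{Mos}. The known bounds, from \cite{BST} and \cite{BW} respectively, are
\[
\frac{(\ln2-o(1))\ln^2d}{2\ln\ln d}\le\la_R\le(e+o(1))\ln^2d.
\]
The correct constant comes from a recursion that does not involve $d$. Fix $c>0$ and put $U_0=1$. Given the law of $U_j$, let $U_j'$ be an independent copy, and define a finite measure $\rho_j$ on $(0,\infty)$ and the law of $U_{j+1}$ by
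\begin{equation}\label{e:limit}
\int\varphi\,d\rho_j=\frac1c\,\E\big[U_j'\,\varphi(U_j/U_j')\big],\qquad U_{j+1}=\prod_{r\in\Pi_j}(1+r),
\end{equation}
where $\Pi_j$ is a Poisson process of intensity $\rho_j$. Let $c_*$ be the infimum of those $c$ for which $(U_j)$ is tight.

\begin{maintheorem}\label{t:tree}
As $d\to\infty$ we have $\la_R=(c_*+o(1))\ln^2d$. Equivalently, the critical density is
\[
\al_R=\frac1d\big(\ln d+\ln\ln d+\ln c_*+o(1)\big).
\]
The constant satisfies $2.25<2(\sqrt2-1)e\le c_*\le2.6<e$.
\end{maintheorem}

Thus neither of the earlier bounds is sharp. Following \cite{BST}, we say that $G_n$ has non-reconstruction if, for a uniform vertex $u$,
\begin{equation}\label{e:graphrec}
\lim_{k\to\infty}\limsup_n\ \E\big|\P_{G_n}\big(\sigma_u=1\mid\sigma(\partial B_u(k))\big)-\al\big|=0,
\end{equation}
where $B_u(k)$ is the ball of radius $k$ about $u$. The following equivalence was proved in \cite{BST} for large $d$ and the range of $\al$ given above.

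\begin{maintheorem}\label{t:graph}
For all $d\ge3$ and $\la>0$, the graph $G_n$ has non-reconstruction if and only if $T_d$ does.
\end{maintheorem}

\subsection{Related work}
The closest earlier work is that of Chen, Wang and Zhang \cite{CWZ}. For every $d\ge3$ they establish the threshold. They show that, away from it, three notions of replica symmetry agree: decay of two-point correlations, the identity $\phi=\Phi$, and nonpositivity of a Bethe functional. They also prove that
\[
\al_\cond=\frac{2\ln d-2\ln\ln d+2-2\ln2+o(1)}{d}.
\]
We claim no novelty for Propositions~\ref{p:free} and~\ref{p:interval} below, which are included to keep the paper self-contained. We also regard the case $\la<\la_\cond$ of Theorem~\ref{t:local} as essentially contained in their work. What Theorem~\ref{t:local} adds is the critical point and part (b). Theorem~\ref{t:cond} reduces their error $o(1/d)$ to $o(\ln^2d/d^2)$. This is the scale on which $\al_\cond$ separates from $\al_\FM$ and from the independence ratio found by Ding, Sly and Sun \cite{DSS}. Local limits of Ising and Potts measures have been studied through the annealed entropy by Shriver \cite{Shr}.

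Barbier, Krzakala, Zdeborov\'a and Zhang \cite{BKZZ} predicted by the cavity method that for $d<16$ condensation occurs at the Kesten--Stigum point $(d-1)p^2=1$. Theorem~\ref{t:cond} confirms this for $d=3$. We do not settle the cases $4\le d\le15$.

For colorings, Sly \cite{Sly} located the reconstruction threshold up to the constant order term, and Sly and Zhang \cite{SZ} showed that it lies strictly below the freezing threshold. Budzynski and Semerjian \cite{BS} derived, non-rigorously, a limiting functional equation for that term for colorings and hypergraph bicolorings. Our recursion \eqref{e:limit} is a hardcore analogue of their equation. The lower bound $2(\sqrt2-1)e$, and the use of the moment of order $\frac12$ to obtain it, correspond to theirs. Their numerical solution suggests $c_*\approx e^{0.871}\approx2.39$, which we do not prove. See \cite{WYYZ} for recent work on the reconstruction threshold of random $k$-SAT.

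\subsection{Local weak convergence}\label{s:lwc}
We use two notions from \cite{MMS,BST}. When $B_u(k)$ is a tree, identify it with the ball in $T_d$ by a uniformly random isomorphism.

\begin{definition}
The hardcore measure on $G_n$ \emph{converges in probability locally} to $\nu$ if for each $k$ the total variation distance between its marginal on $B_u(k)$ and the corresponding marginal of $\nu$ tends to $0$ in probability over $G_n$ and a uniform vertex $u$. It \emph{converges locally on average} to $\nu$ if for each $k$ the marginal converges after being averaged over $G_n$ and $u$.
\end{definition}

The first notion implies the second. It was suggested in \cite{BST} that convergence on average should persist in the condensed phase. Theorem~\ref{t:local} shows that the two notions in fact hold for the same fugacities.

\subsection{Outline of the proof}
Section~\ref{s:tree} proves Theorem~\ref{t:tree}. Near $\la_R$ the posterior odds at a vertex live on two scales, of orders $1$ and $\la$. Two steps of the tree recursion couple these scales and produce \eqref{e:limit}. The difficulty is to control the intermediate scales uniformly in the depth. We show that tightness of \eqref{e:limit} forces $(\E\sqrt{U_j})^2\le c$. This is exactly the inequality that makes the intermediate scales contract.

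Section~\ref{s:partition} characterizes the identity $\phi=\Phi$ by a variational problem. Section~\ref{s:local} proves Theorems~\ref{t:local} and~\ref{t:graph}. For Theorem~\ref{t:local}(a) we rewire a bounded number of random edges. This preserves the law of the graph, so the logarithm of the ratio of the two partition functions has mean zero. When $\phi=\Phi$ the ratio itself has mean $1+o(1)$, and so it must be close to $1$. The argument needs no slack in $\la$, which is why it reaches the threshold. Part (b) comes from deleting a small linear number of vertices. Section~\ref{s:tech} analyses the variational problem and proves Theorem~\ref{t:cond}.

\section{The reconstruction threshold on the tree}\label{s:tree}

\subsection{The tree recursion}
Put $b=d-1$, $\bar r=p/(1-p)$ and $\kappa=b\bar r$. The likelihood ratio at the root of $T_d$ is a product over its branches, so it suffices to study reconstruction on the $b$-ary tree.

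On this tree let $R\in[0,\la]$ be the odds that the root is occupied, under the hardcore measure with the spins at depth $k+1$ as boundary condition. Write $A=\la/R$. For $k\ge1$ we have $A=\prod_{i\le b}(1+R_i)$, where the $R_i$ are the odds in the subtrees of the children. The likelihood ratio of the boundary, for an occupied against an unoccupied root, is $R/\bar r$.

From now on $R$ is sampled given that the root is unoccupied, and $A$ given that it is occupied. Then $A=1$ for $k=0$. For $k\ge1$ the $R_i$ are independent copies of the variable $R$ for $k-1$. Moreover $\E R=\bar r$, and
\begin{equation}\label{e:bayes}
b\,\E\varphi(R)=\frac\kappa\la\,\E[A\,\varphi(\la/A)]\qquad\text{whenever }\varphi(0)=0 .
\end{equation}
Non-reconstruction means that $R\to\bar r$ in probability as $k\to\infty$.

For any random variable $R\ge0$, call $m(a)=b\,\E\min(R,a)$ its \emph{profile}. Let $A(m)$ be a product of $b$ independent copies of $1+R$, and put
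\[
F_A(t)=\E\min(A,t),\qquad \sT m(a)=\kappa\,\E\min\Big(1,\frac{aA(m)}\la\Big)=\frac{\kappa a}{\la}F_{A(m)}(\la/a).
\]
By \eqref{e:bayes}, the profiles of the odds at successive depths are $m_0(a)=\kappa\min(1,a/\la)$ and $m_{k+1}=\sT m_k$.

\begin{lemma}\label{l:compare}
Let $R,\bar R$ have profiles $m,\bar m$. Let $\tilde A$ be a product of $b-1$ independent factors, of which a uniformly random number in $\{0,\dots,b-1\}$ are distributed as $1+R$ and the rest as $1+\bar R$. Then
\[
F_{A(m)}(t)-F_{A(\bar m)}(t)=\E\big[\tilde A\cdot(m-\bar m)(t/\tilde A-1);\ \tilde A<t\big].
\]
\end{lemma}

\begin{proof}
Replace the factors one at a time. The quantity $\min(u(1+r),t)$ equals $u+u\min(r,t/u-1)$ if $u<t$, and equals $t$ otherwise.
\end{proof}

With $w(a)=(1+a)^{-3/2}$ we have the elementary identities
\begin{equation}\label{e:sqrt}
\sqrt u=\frac14\int_0^\infty\min(u,t)\,t^{-3/2}dt,\qquad \sqrt{1+r}-1=\frac14\int_0^\infty\min(r,a)\,w(a)\,da .
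\end{equation}

\subsection{The limiting recursion}
In \eqref{e:limit} we have $\E U_{j+1}=\exp(\E U_j/c)$, so all means are finite. Write $F_j=F_{U_j}$, $y_j=\E\sqrt{U_j}$ and
\[
g_j(a)=\int\min(r,a)\,\rho_j(dr)=\frac1c\,\E\min(U_j,aU_j')=\frac1c\,\E F_j(aU_j').
\]
By \eqref{e:sqrt}, $4y_j=\int F_j(t)t^{-3/2}dt$ and $4\ln y_{j+1}=\int g_jw$.

Let $R$ have law $\rho_j/b$ off zero, with the remaining mass at zero. Its profile is $g_j$, and $A(g_j)\to U_{j+1}$ in total variation as $b\to\infty$. Note also that $\E\min(U,aV)$, for independent $U$ and $V$, is monotone in each of $F_U$ and $F_V$. Lemma~\ref{l:compare} and induction therefore show that $F_j$, $g_j$ and $y_j$ are nondecreasing in $j$ and nonincreasing in $c$.

\begin{lemma}\label{l:half}
The sequence $(U_j)$ is tight if and only if $y_j^2\le c$ for all $j$. Moreover $2(\sqrt2-1)e\le c_*\le2.6$.
\end{lemma}

\begin{proof}
A bound on $y_j$ gives tightness. For the converse, if $c\ge e$ then $y_j^2\le\E U_j\le e\le c$. So let $c<e$, in which case $\E U_j\to\infty$. Let $U$ be the weak limit of $U_j$, so that $F=F_U=\lim F_j$ is unbounded and $\E\sqrt U=\lim y_j$. Since $\E[1/U_{j+1}]\le e^{-g_j(1)/2}$, tightness implies that $g_j(a)$ is bounded in $j$ for each $a$.

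Suppose that $(\E\sqrt U)^2>c$. Choose a continuity point $K$ of the law of $U$ such that
\[
\theta=c^{-1}\,\E[\sqrt U;U\le K]^2>1 .
\]
At most one point $r\in\Pi_j$ satisfies both $r>K$ and $U_{j+1}/(1+r)\le K$. By the Mecke formula,
\begin{align*}
F_{j+1}(t)&\ge\int_{r>K}\E[\min(rU_{j+1},t);U_{j+1}\le K]\,\rho_j(dr)\\
&\ge\E[U_{j+1}\,g_j(t/U_{j+1});U_{j+1}\le K]-Kg_j(K).
\end{align*}
Letting $j\to\infty$ gives, for a constant $C$,
\[
F(t)+C\ge c^{-1}\,\E[UF(tU'/U);\ U,U'\le K].
\]
Write $F(t)=\sqrt t\,e^{h(\ln t)}$. The function $h$ is $\frac12$-Lipschitz, because $F$ increases and $F(t)/t$ decreases. Let $\zeta=\ln(U'/U)$ under the law reweighted by $\sqrt{UU'}\,1\{U,U'\le K\}$. This variable is bounded and symmetric. As $F(t)\to\infty$, Jensen's inequality gives
\[
h(x)\ge\tfrac12\ln\theta+\E h(x+\zeta)\qquad\text{for all large }x.
\]
But the integral of $2h(x)-h(x+\zeta)-h(x-\zeta)$ over any interval is at most $\zeta^2$. Integrating over a long interval gives a contradiction.

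For the bounds, put $v=2\sqrt{U_jU_j'}/(U_j+U_j')\le1$. Symmetrizing in $U_j$ and $U_j'$ gives
\[
\ln y_{j+1}^2=c^{-1}\,\E[(U_j+U_j')(\sqrt{1+v}-1)].
\]
Now $(\sqrt2-1)v\le\sqrt{1+v}-1\le v/2-v^2/16$ and $U_j,U_j'\ge1$. Hence
\[
2(\sqrt2-1)\,y_j^2\le c\ln y_{j+1}^2\le y_j^2-\tfrac18 .
\]
If $y_j$ is bounded, the left inequality and $\ln z\le z/e$ give $c\ge2(\sqrt2-1)e$. For $c=2.6$, the right inequality preserves the bound $y_j^2\le c$, because $2.6\ln2.6>2.475$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:tree}}
If $\la=c\ln^2d$ then $\kappa\sim\ln d$, so $\la/\kappa^2\to c$, and $d\al=\ln d+\ln\ln d+\ln c+o(1)$. The theorem therefore follows from Lemma~\ref{l:half} and the next two propositions.

\begin{proposition}\label{p:nonrec}
If reconstruction holds at $\la=c\ln^2d$ for infinitely many $d$, then the sequence $(U_j)$ with parameter $c$ is tight.
\end{proposition}

\begin{proof}
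By backward martingale convergence, the odds converge as the depth grows. The limit $R$ is not constant, and its profile satisfies $m=\sT m$. Let $A=A(m)$. Positive constants $c_1,c_2,C$ depend only on $c$.

We first show that $A$ is tight as $d\to\infty$. Let $A'$ be the product of the first $\lfloor b/2\rfloor$ factors of $A$, and suppose that $\P(A'\ge t)\ge\eps$. Then $m(\la/t)=\kappa\,\E\min(1,A/t)\ge\eps\kappa$. For the remaining factors use
\[
\min\Big(1,x\prod(1+R_i)\Big)\ge1-e^{-x\sum R_i},\qquad \E e^{-xR}\le1-\frac{x\,m(1/x)}{2b},
\]
with $x=t/\la$. This gives
\begin{equation}\label{e:mone}
m(1)\ge\eps\kappa\big(1-e^{-\eps t\kappa/4\la}\big)\ge c_1\eps\min(\eps t,\kappa).
\end{equation}
Also $\E[1/A']\le e^{-m(1)/5}$, so \eqref{e:mone} applies with $\eps=\frac12$ and $t=\frac12e^{m(1)/5}$. It follows that either $m(1)\le C$ or $m(1)\ge c_2\kappa$.

Suppose that $m(1)\ge c_2\kappa$, and let $\chi=\operatorname{Var}(R)/\bar r^2>0$. By \eqref{e:bayes} and the identity $\la/\bar r=(1+\bar r)^b$,
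\[
1+\chi=\frac{\E[\la/A]}{\bar r}=\Big(\E\frac{1+\bar r}{1+R}\Big)^b=\Big(1+\E\frac{(R-\bar r)^2}{(1+R)(1+\bar r)}\Big)^b\le e^{\kappa\bar r\chi}.
\]
Here $\kappa\bar r\chi\le\kappa\,\E[\la/A]\le\kappa\la e^{-c_2\kappa/5}\le1$ for large $d$. So $\chi\le2\kappa\bar r\chi$, which is impossible because $\kappa\bar r\to0$. Therefore $m(1)\le C$. By \eqref{e:mone}, $A'$ is tight, and hence so is $A$.

Pass to a subsequence along which $A$ converges in law to some $U$. The product $S$ of $b-1$ of its factors has the same limit, since $\E R\to0$. For fixed $K$, the events $\{R_i\ge\la/K,\ A/(1+R_i)<\la/K\}$ are disjoint. So \eqref{e:bayes} gives, with $A$ and $S$ independent,
\[
m(a)=\sT m(a)\ge\frac{\kappa^2}{\la}\,\E[\min(A,aS);\ A\le K,\ S<\la/K].
\]
Letting $d\to\infty$ and then $K\to\infty$, we get $\liminf m(a)\ge c^{-1}\E\min(U,aU')$.

We claim that $F_j\le F_U$ for all $j$. This holds for $j=0$. If it holds for $j$, then $g_j\le\liminf m$, and by monotonicity in $a$ we have $(g_j-m)_+\to0$ locally uniformly. Lemma~\ref{l:compare} then gives $F_{j+1}\le F_U$. Finally $\sup_j\P(U_j\ge t)\le F_U(t)/t$, which tends to $0$ as $t\to\infty$.
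\end{proof}

\begin{proposition}\label{p:rec}
Suppose that $(U_j)$ is tight for the parameter $c$, and let $c'>c$. Then reconstruction holds at $\la=c'\ln^2d$ for all large $d$.
\end{proposition}

\begin{proof}
Let $F=\lim F_j$, $y=\lim y_j$ and $\gamma=\kappa/\sqrt\la$, so that $\gamma\to1/\sqrt{c'}$. By Lemma~\ref{l:half} we can fix $\theta$ with $y/\sqrt{c'}<\theta<1$. Further constants will be chosen in the order $M,\delta,\eta,\eps,j$, and then $d$ is taken large.

Define a measure $\rho'$ by $\int\varphi\,d\rho'=\frac\kappa\la\E[U_j\varphi(\la/U_j)]$. Its mass is $O_j(1/\kappa)$. Let $\bar R$ have law $(\rho_j+\rho')/b$ off zero. Its profile is
\[
\bar m(a)=g_j(a)+\frac{\kappa a}\la F_j(\la/a).
\]
Put $N(m)=\int(m-\bar m)_+\,w$. We will show that $N(m)\le\eps$ implies $N(\sT m)\le\eps$.

The substitution $t=\la/a$ gives, for any function $G\ge0$,
\begin{equation}\label{e:subst}
\int\frac{\kappa a}\la\,G(\la/a)\,a^{-3/2}da=\gamma\int G(t)\,t^{-3/2}dt .
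\end{equation}
Thus $\int\bar mw\le4\ln y+4\gamma y$. By \eqref{e:sqrt}, $N(m)\le1$ implies that $\E\sqrt{A(m)}$ and $\E\sqrt{\tilde A}$ are at most a constant independent of $j$ and $d$. Since $m_0\le\bar m$, the claimed invariance bounds $\E\sqrt{A(m_k)}$ uniformly in $k$. Under non-reconstruction we would have $A(m_k)\to\la/\bar r$ in probability, and $\la/\bar r\to\infty$ with $d$. So it suffices to prove the invariance. Assume that $N(m)\le\eps$.

\emph{1) Large and small $a$.} By Lemma~\ref{l:compare}, $\sT m\le\sT\bar m+D$, where
\[
D(a)=\frac{\kappa a}\la\,\E\Big[\tilde A\cdot(m-\bar m)_+\Big(\frac\la{a\tilde A}-1\Big);\ \tilde A<\la/a\Big].
\]
Substituting $u=\la/(a\tilde A)-1$ gives, for every $M\ge0$,
\begin{equation}\label{e:gain}
\int_M^\infty D(a)\,a^{-3/2}da\le\gamma\,\eps\,\E[\sqrt{\tilde A};\tilde A\le\la/M].
\end{equation}
On the event in \eqref{e:gain}, every factor $1+r$ of $\tilde A$ has $r\le\la/M$. Let $M>16$, $\la\ge M$ and $a_0=\la/\sqrt M$. For such $r$,
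\[
\sqrt{1+r}-1-\frac14\int_0^{a_0}\min(r,a)w(a)\,da=\frac r{2\sqrt{1+a_0}}\le2M^{-1/4}(\sqrt{1+r}-1).
\]
Therefore
\begin{align*}
(1-2M^{-1/4})\ln\E[\sqrt{\tilde A};\tilde A\le\la/M]&\le\frac14\int_0^{a_0}\max(m,\bar m)\,w\\
&\le\ln y+\frac\gamma4\int_{\sqrt M}^\infty F(t)t^{-3/2}dt+\frac\eps4 .
\end{align*}
Since $\int F(t)t^{-3/2}dt=4y<\infty$, we can fix $M$ so that \eqref{e:gain} is at most $\theta\eps$ for all small $\eps$, all $j$ and all large $d$. Taking $M=0$ in \eqref{e:gain} instead gives
\begin{equation}\label{e:total}
\int_0^\infty D(a)a^{-3/2}da\le C\eps,
\end{equation}
with $C$ independent of $\eps$, $j$ and $d$. So we can fix $\delta\in(0,1)$ such that $\int_0^\delta Dw\le\frac12(1-\theta)\eps$.

\emph{2) The image of $\bar m$.} Let $S$ be the product of those factors of $A(\bar m)$ that are drawn from $\rho_j$. Split according to whether zero, one or several factors are drawn from $\rho'$. With $S$ independent of $U_j$, we get
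\[
\sT\bar m(a)\le\frac{\kappa a}\la F_S(\la/a)+\frac{\kappa^2}\la\,\E\min\big(U_j,\ aS(1+U_j/\la)\big)+O_j(1/\kappa).
\]
As $d\to\infty$ with $j$ fixed, $S\to U_{j+1}$ in law, and $\E S\le\E U_{j+1}$. So the first term tends to $0$ for fixed $a$. The second term is bounded uniformly in $a$, and tends to $\E\min(U_j,aU_{j+1})/c'\le(c/c')g_{j+1}(a)$. Hence, uniformly on $[\delta,M]$,
\begin{equation}\label{e:core}
\sT\bar m\le(c/c')\,g_{j+1}+o(1).
\end{equation}
By \eqref{e:subst} and dominated convergence, we also have
\begin{equation}\label{e:source}
\limsup_{d\to\infty}N(\sT\bar m)\le\frac4{\sqrt{c'}}(y_{j+1}-y_j)+4\ln\frac{y_{j+2}}{y_{j+1}},
\end{equation}
and the right side tends to $0$ as $j\to\infty$.

\emph{3) Intermediate $a$.} Fix $\eta>0$ with $(1+\eta)^3c\le c'$, and let $a\in[\delta,M]$. By \eqref{e:total}, some $a'\in[a,(1+\eta)a]$ has $D(a')\le C'\eps$, where $C'$ does not depend on $\eps$, $j$ or $d$. The function $\sT m$ increases and $\sT\bar m(a)/a$ decreases, so
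\[
\sT m(a)\le\sT m(a')\le(1+\eta)\,\sT\bar m(a)+C'\eps .
\]
The concave functions $g_j$ increase to a finite limit and are at least $\delta/c$ on $[\delta,M]$. So $g_{j+1}\le(1+\eta)g_j$ there for large $j$. By \eqref{e:core},
\[
\sT m(a)\le\frac{g_j(a)}{1+\eta}+C'\eps+o(1)\le g_j(a)\le\bar m(a),
\]
provided that $\eps$ is small, $j$ is large and $d$ is large.

Combining the three steps gives $N(\sT m)\le\theta\eps+\frac12(1-\theta)\eps+N(\sT\bar m)$. By \eqref{e:source} this is at most $\eps$ for large $j$ and $d$.
\end{proof}

\section{Partition function of the random $d$-regular graph}\label{s:partition}

\subsection{Configuration model}
We generate $G_n$ from a uniform perfect matching of $dn$ half-edges. A vertex with a loop is unoccupied. The graph is simple with probability bounded away from zero, so statements that hold with high probability transfer to the uniform simple graph. In this section and the next, $C$ denotes positive constants that may depend on $d$ and $\la$.

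Salez \cite[Theorem 1]{Sal}, extending \cite{BGT}, proved that $f(G_n)/n$ converges almost surely to a constant for every graph parameter $f$ with the following properties: $f$ is additive over disjoint unions, and the matrices $(f(G+uv)-f(G))_{u,v}$ are uniformly bounded and conditionally negative semidefinite. For $f=\ln Z$ the entries are
\[
\ln\big(1-\P_G(\sigma_u=\sigma_v=1)\big)=-\sum_{i\ge1}\P_G(\sigma_u=\sigma_v=1)^i/i,
\]
so these conditions hold. Thus $n^{-1}\ln Z_{G_n}\to\phi(\la)$. The limit is convex in $\ln\la$, hence continuous.

Encode the spin at $v$ as $\xi_v=1$ if $v$ is occupied and $\xi_v=-p$ otherwise. Let $\bE$ denote expectation over independent spins, each occupied with probability $\al$. Then $\bE\xi=0$ and $\bE\xi^2=p$. For a graph $H$ put
\[
L(H)=\bE\prod_{uv\in E(H)}(1-\xi_u\xi_v),
\]
and write $\av{\cdot}_H$ for the corresponding Gibbs average. If $H$ is $d$-regular on $n$ vertices, then counting edges of each type shows that $L(H)=e^{-n\Phi}Z_H$ and that $\av\cdot_H$ is the hardcore measure. If $H$ is a finite subtree of $T_d$, then $L(H)=1$ and $\av\cdot_H$ is the marginal of $\nu$.

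Let $\mathcal P$ be the set of laws on $[-p,1]$ with mean zero, and let $\Lambda(x)=x\ln x$. For independent $X,X_1,X_2,\ldots\sim\pi$ and $X'\sim\pi'$, with $\pi,\pi'\in\mathcal P$, define
\begin{gather*}
\Gamma(\pi,\pi')=\E\Lambda(1-XX')=\sum_{i\ge2}\frac{\E X^i\,\E X'^{\,i}}{i(i-1)},\qquad V(\pi)=\E\Lambda\Big(\bE\prod_{i=1}^d(1-\xi X_i)\Big),\\
\B(\pi)=V(\pi)-\frac d2\Gamma(\pi,\pi),\qquad \Delta=\max_{\pi\in\mathcal P}\B(\pi).
\end{gather*}
The series shows that $\Gamma$ extends to a positive semidefinite bilinear form. The maximum exists by compactness, and $\Delta\ge\B(\delta_0)=0$.

\begin{proposition}\label{p:free}
If $\Delta=0$ then $\phi=\Phi$. If $\Delta>0$ then $\phi<\Phi$.
\end{proposition}

\begin{proposition}\label{p:interval}
The set of $\la$ with $\Delta=0$ is a bounded interval $(0,\la_\cond]$.
\end{proposition}

Proposition~\ref{p:interval} is proved in Section~\ref{s:tech}. The proof of Proposition~\ref{p:free} follows the method of \cite{CKPZ,CHLMPP}. It combines the cavity scheme of \cite{ASS}, an interpolation, and Montanari's pinning argument \cite{Mon}.

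\subsection{The planted model}
Fix $\pi\in\mathcal P$ and $\eta\in[0,1]$, and let $2m+j+k=dn$. Assign the half-edges by a uniform bijection to $dn$ \emph{slots}, consisting of $m$ pairs, $j$ \emph{fields} and $k$ \emph{cavities}. The weight of a configuration is a product of the following factors.
\begin{itemize}
\item A pair is an edge $uv$, with factor $1-\xi_u\xi_v$.
\item A field at $v$ has factor $1-X\xi_v$, with an independent label $X\sim\pi$.
\item Each vertex has factor $1+Y_v\xi_v$. The independent label $Y_v$ takes each of the values $\pm\frac12$ with probability $\eta/2$, and is $0$ otherwise.
\end{itemize}
Call the resulting structure $H$, and define $L(H)$ and $\av\cdot$ using all these factors. Vacating a vertex decreases the weight of a configuration by at most a constant factor. Hence adding or removing a factor changes $\ln L$ by $O(1)$.

The \emph{planted law} $\hat\P$ of $(\sigma,H)$ is obtained by reweighting the law of $H$ by $L(H)$ and then sampling $\sigma$ from $\av\cdot$. Let $\bar\xi$ be the mean of $\xi$ over the cavities.

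\begin{lemma}\label{l:conc}
Uniformly over these ensembles, $n^{-C}\le\E L\le n^C$ and
\[
\hat\P\big(|\bar\xi|\ge k^{-1/2}\ln^2n\big)=n^{-\omega(1)},\qquad \hat\P\big(\big||\sigma|-\al n\big|\ge x\big)\le n^Ce^{-2x^2/n}.
\]
Suppose that $f(\sigma,H)$ changes by $O(1)$ when one spin or label is changed, or when two half-edges exchange slots. Then $\hat\P(|f-\hat\E f|\ge x)\le n^Ce^{-x^2/Cn}$.
\end{lemma}

\begin{proof}
Let $\tau$ list the spins seen at the slots, and let $\omega$ consist of $\sigma$, $\tau$ and the labels. Define a product law $\Q$ for $\omega$ as follows. The vertices, pairs, fields and cavities are independent. Each of them has Bernoulli$(\al)$ spins and its original label distribution, reweighted by its own factor. If $\beta$ is the Binomial$(dn,\al)$ mass function, then
\[
\E L\cdot\hat\P(d\omega)=\Q(d\omega)\,\frac{1\{|\tau|=d|\sigma|\}}{\beta(d|\sigma|)} .
\]
Under $\Q$, the count $|\sigma|$ is Binomial$(n,\al)$. The count $|\tau|$ is independent of it, and is a sum of $m$ Bernoulli$(2\al)$ and $j+k$ Bernoulli$(\al)$ variables. The moment generating function of $|\tau|$ is at most that of $\beta$, so Chernoff's bound gives $\Q(|\tau|=a)\le(dn+1)\beta(a)$. Thus $\E L\le dn+1$. The local limit theorem at $|\sigma|=\lfloor\al n\rfloor$ gives $\E L\ge n^{-C}$, and the tail bound for $|\sigma|$ follows.

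When $||\sigma|-\al n|\le x$ we have $1/\beta(d|\sigma|)\le n^Ce^{Cx^2/n}$. So for every event $\mathcal E$ depending on $\omega$ and every $x\ge0$,
\begin{equation}\label{e:transfer}
\hat\P(\mathcal E)\le n^C\big(e^{-2x^2/n}+e^{Cx^2/n}\Q(\mathcal E)\big).
\end{equation}
Taking $x=\sqrt n\ln n$ and applying Hoeffding's inequality under $\Q$ gives the bound on $\bar\xi$.

Given $\omega$, the bijection is uniform among those that respect spins. By Azuma's inequality, $f$ has Gaussian tails at scale $\sqrt n$ about $\hat\E[f\mid\omega]$. If $\omega$ and $\omega'$ differ in $D$ coordinates, their bijections can be coupled to differ in $O(D)$ places. Indeed, within each spin class one needs $O(D)$ steps, each of which either renames an element, or adds or removes an element on both sides together with a random transposition. Hence $\hat\E[f\mid\omega]$ is Lipschitz for the Hamming distance, and it extends to a Lipschitz function on the whole product space. Now apply McDiarmid's inequality under $\Q$, followed by \eqref{e:transfer} with $x$ a small multiple of the deviation.
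\end{proof}

\subsection{Adding factors at cavities}
Let $N\to\infty$, and consider ensembles with $n\asymp N/\ln N$ or larger, $n\le N$ and $k\asymp N^{2/3}$. Let $\Psi$ be the average of $\hat\E\ln L$ over $\eta$ uniform in $[0,\eta_0]$, where $\eta_0=1/\ln N$. Write $\bar\E$ for expectation over $\eta$ and the planted $H$.

The empirical law of $\av{\xi_v}$ over the cavities has mean $\av{\bar\xi}$, which is $o(1)$ in probability by Lemma~\ref{l:conc}. Mix it with a point mass at $1$ or $-p$, of weight $O(|\av{\bar\xi}|)$, to obtain a law $\pi_H\in\mathcal P$.

\begin{lemma}\label{l:cavity}
Let $z$ be a bounded random multilinear polynomial in $r\le2d$ variables, independent of $H$. Suppose that $z\ge0$ on $\{-p,1\}^r$, that $z(-p,\dots,-p)$ is bounded away from $0$, and that $\E z$ has constant term $1$ and no linear terms. Attaching $z$ as a new factor to $r$ uniformly chosen cavities increases $\Psi$ by
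\[
\bar\E\,\Lambda(z(x_1,\dots,x_r))+o(1),
\]
where the $x_i$ are independent with law $\pi_H$.
\end{lemma}

\begin{proof}
The new partition function is $L\av z$. So for fixed $\eta$ the increase is
\[
\frac{\hat\E[(\av z-1)(\ln L-\hat\E\ln L)]+\hat\E\Lambda(\av z)}{\hat\E\av z}.
\]
Averaging over $z$ and its position gives $\E[\av z\mid H]=1+O(\av{\bar\xi^2}+1/k)$. By Lemma~\ref{l:conc}, the denominator is $1+o(1)$ and the first term of the numerator is $O(k^{-1}\sqrt n\ln^5n)=o(1)$. It remains to show that the spins at the chosen cavities are asymptotically independent under $\av\cdot$, on average over $\eta$.

Under $\hat\P$, the law of everything except $Y$ is independent of $\eta$. With probability $\eta$ the label $Y_v$ equals a noisy observation $\tilde Y_v$ of $\sigma_v$, with conditional mean $\xi_v/4$. The measure $\av\cdot$ is the posterior. Let $J$ be the set of vertices at fewer than $r$ random cavities. The entropy of $\sigma(J)$ given $H$ lies in $[0,r\ln2]$, and its derivative in $\eta$ is
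\[
-\sum_vI\big(\sigma(J);\tilde Y_v\mid H\text{ without }Y_v\big).
\]
So when $v$ is at a further random cavity, this mutual information is $O(1/k\eta_0)$ on average. Also $Y_v=0$ outside an independent event of probability $\eta$. By Pinsker's inequality, the covariance under $\av\cdot$ of $\xi_v$ with $\prod_{u\in J}\xi_u$ is $o(1)$ on average. Induction on the degree now allows us to replace each monomial in $\av z$ by the corresponding product of means.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:free}]
Fix an even $k\sim N^{2/3}$. Let $\Psi_n$ denote $\Psi$ with $n$ vertices, $k$ cavities and no fields. We first show that $\Psi_N=N\Delta+o(N)$.

\emph{Upper bound.} Start with $n$ vertices, $k+2d$ cavities and no fields. Adding $d$ random edges gives the ensemble of $\Psi_n$. By Lemma~\ref{l:cavity} this increases $\Psi$ by $d\,\bar\E\Gamma(\pi_H,\pi_H)+o(1)$. Alternatively, add two vertices, each joined to $d$ cavities. Each contributes a factor $\bE[(1+Y\xi)\prod_{i\le d}(1-\xi\xi_i)]$, with only its own spin $\xi$ averaged. This increases $\Psi$ by $2\bar\E V(\pi_H)+o(1)$.

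The second operation gives the ensemble of $\Psi_{n+2}$, conditioned on the event $\mathcal G$ that the last two vertices are non-adjacent and carry no loop or cavity. We check that the conditioning is harmless. The proportion of pairs of vertices with this property is $(1-k/n)^2+O((1+K)/n)$, where $K$ counts the loops and the pairs of cavities sharing a vertex. Given a typical $\omega$, two given slots share a vertex with probability $O(1/n)$, so $\hat\E K=O(k^2/n)$. By symmetry and Lemma~\ref{l:conc}, $\hat\P(\mathcal G)\to1$ and
\[
\hat\E[(\ln L-\hat\E\ln L)1_{\mathcal G}]=O(k^2n^{-3/2}\ln n)=o(1).
\]
Hence $\Psi_{n+2}-\Psi_n=2\bar\E\B(\pi_H)+o(1)\le2\Delta+o(1)$. Summing from $n\approx N/\ln N$ gives $\Psi_N\le N\Delta+o(N)$.

\emph{Lower bound.} Take $n=N$ and start with $m$ edges, $j$ fields and $k+2$ cavities. By Lemma~\ref{l:cavity}, the value of $\Psi$ after adding an edge, minus its value after adding two fields, is
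\[
\bar\E[\Gamma(\pi_H,\pi_H)-2\Gamma(\pi_H,\pi)]+o(1)\ge-\Gamma(\pi,\pi)+o(1).
\]
When there are no edges, $L$ is a product over vertices of conditionally independent terms of mean one, and so $\Psi=NV(\pi)+o(N)$. Trading fields for edges gives $\Psi_N\ge N\B(\pi)+o(N)$ for every $\pi\in\mathcal P$.

\emph{Conclusion.} Removing the labels $Y$ changes $\Psi_N$ by $O(\eta_0N)$. Matching the last $k$ cavities changes $\ln L$ by $O(k)$, and changes the planted law of the rest by a density $e^{O(k)}$. By Lemma~\ref{l:conc}, this moves the mean of $\ln L$ by $O(\sqrt{Nk})$. So for $L=L(G_n)$ we have $\hat\E\ln L=n\Delta+o(n)$, with exponential concentration at scale $n$.

If $\Delta>0$, then $\E[L;L\le e^{n\Delta/2}]\le e^{-n/C}$. Together with $\E L\le n^C$ and Markov's inequality, this shows that $L$ is exponentially small with high probability. So $\phi<\Phi$.

If $\Delta=0$, then $\hat\P(|\ln L|\le\eps n)\to1$ for every $\eps>0$. Hence $\P(\ln L\ge-\eps n)\ge e^{-2\eps n}$ for large $n$. Azuma's inequality gives $\E\ln L\ge-(\eps+C\sqrt\eps)n$, and so $\phi=\Phi$.
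\end{proof}

\section{Local weak convergence to the free measure}\label{s:local}

\subsection{At and below the threshold}
In this subsection we assume only that $\phi(\la)=\Phi(\la)$. We write $G=G_n$.

\begin{lemma}\label{l:empirical}
Let $f_e$ be a bounded function of the graph and the spins within a fixed distance of a directed edge $e$. The average $\bar f$ of $f_e$ over all directed edges tends to $\nu(f)$ in probability, over $G$ and a hardcore configuration on $G$.
\end{lemma}

\begin{proof}
Under $\hat\P$ we have $|\sigma|/n\to\al$. Given $\sigma$, the matching is uniform among those with no edge inside $\sigma$. So the partner of an unoccupied half-edge is occupied with probability $p+o(1)$, and exploring a neighbourhood gives $\hat\E\bar f\to\nu(f)$. By Lemma~\ref{l:conc},
\[
\E\big[L\av{1\{|\bar f-\nu(f)|>\eps\}}\big]\le e^{-\gamma n}
\]
for some $\gamma=\gamma(\eps)>0$. Since $L\ge e^{-\gamma n/2}$ with high probability, Markov's inequality gives the claim.
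\end{proof}

The effect of cutting an edge can be expressed by a local observable. For a function $g$ on $\{-p,1\}^2$ and a directed edge $e=uv$, put
\[
g_e=\frac{g(\xi_u,\xi_v)}{1-\xi_u\xi_v}+g(1,1)\,\frac{\la(1-p)}{1+p}\,\sigma_u\prod_{x\sim v,\ x\ne u}(1-\sigma_x).
\]
This is bounded on independent sets. Let $H$ be obtained from $G$ by cutting edges $e_i=u_iv_i$, $i\le K$, whose radius $2$ neighbourhoods are disjoint trees. Then
\begin{equation}\label{e:cut}
\frac{L(H)}{L(G)}\Big\langle\prod_ig^i(\xi_{u_i},\xi_{v_i})\Big\rangle_H=\Big\langle\prod_ig^i_{e_i}\Big\rangle_G .
\end{equation}
To see this, map a configuration of $H$ to one of $G$ by vacating $v_i$ whenever $u_i$ and $v_i$ are both occupied. The second term of $g_e$ accounts for this case, and its coefficient is the ratio of the weights. Under $\nu$ the second term has mean $\al^2g(1,1)$. Therefore $\nu(g_e)=\bE g$.

\begin{proposition}\label{p:indep}
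Fix $K$, and let $H$ be obtained by cutting $K$ uniformly chosen directed edges of $G$. The law under $\av\cdot_H$ of the spins at the $2K$ endpoints converges in probability to the product Bernoulli$(\al)$ law.
\end{proposition}

\begin{proof}
For a fixed partial matching $M$ of the $2K$ endpoints, put $W_M=L(H+M)/L(G)$. This is bounded above and away from zero. Expand $\prod_{xx'\in M}(1-\xi_x\xi_{x'})$ into monomials and apply \eqref{e:cut}. Averaging over $e_i$ replaces $g^i_{e_i}$ by its empirical mean, up to an error $o(1)$. By Lemma~\ref{l:empirical}, this mean tends to $\bE g^i$. Hence
\[
\E W_M\to\bE\prod_{xx'\in M}(1-\xi_x\xi_{x'})=1.
\]

If $M$ is perfect, then $H+M$ has the same law as $G$, so $\E\ln W_M=0$. Therefore $\E[W_M-1-\ln W_M]\to0$, and $W_M\to1$ in probability.

If $M$ is not perfect, group the unmatched endpoints in pairs. For each pair $\{x,x'\}$, cut a further random edge $yy'$ and add the edges $xy$ and $x'y'$. The resulting ratio of partition functions tends to $1$ by the previous case. Now average it over the further edges only. By \eqref{e:cut} and Lemma~\ref{l:empirical}, this replaces each factor $(1-\xi_x\xi_y)(1-\xi_{x'}\xi_{y'})$ by its mean over independent $\xi_y,\xi_{y'}$, which is $1$. The average is thus $W_M+o(1)$ in probability. So $W_M\to1$ for every $M$.

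Let $S$ be a nonempty set of endpoints, and write $\xi_S=\prod_{x\in S}\xi_x$. If $|S|$ is even, choose a perfect matching $M$ of $S$. Then
\[
W_\emptyset\av{\xi_S}_H=\sum_{M'\subseteq M}(-1)^{|M'|}W_{M'}\to0 .
\]
If $|S|$ is odd, let $U_{\mathbf e}$ be the observable on the right of \eqref{e:cut} that represents $\xi_S$, where $\mathbf e=(e_1,\dots,e_K)$. For an independent tuple $\mathbf e'$, the even case with $2K$ edges gives $\av{U_{\mathbf e}U_{\mathbf e'}}_G\to0$. Let $\sigma^1,\sigma^2$ be independent samples from $\av\cdot_G$. By the Cauchy--Schwarz inequality,
\[
\big(\E_{\mathbf e}\av{U_{\mathbf e}}_G^2\big)^2=\big\langle\E_{\mathbf e}U_{\mathbf e}(\sigma^1)U_{\mathbf e}(\sigma^2)\big\rangle_G^2\le\E_{\mathbf e,\mathbf e'}\av{U_{\mathbf e}U_{\mathbf e'}}_G^2\to0 .
\]
So $\av{\xi_S}_H\to0$ for all nonempty $S$. These moments determine the law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}(a)]
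By Propositions~\ref{p:free} and~\ref{p:interval}, $\phi=\Phi$. Let $B$ be the set of vertices within distance $k$ of a uniform edge. With high probability $B$ induces a tree. In that case $|B|$ is even and an even number $2K$ of edges leave $B$.

Conditionally on this, $G-B$ with its dangling half-edges has the law of $G_{n-|B|}$ with $K$ random edges cut. By Proposition~\ref{p:indep}, the spins at these half-edges are asymptotically independent Bernoulli$(\al)$ under $\av\cdot_{G-B}$. Each edge leaving $B$ therefore contributes a factor that averages to $1$, whatever the spins in $B$. So the marginal on $B$ converges in probability to $\av\cdot_B$, which is the marginal of $\nu$.
\end{proof}

\subsection{Above the threshold}
The \emph{type} of a vertex is ``loop'' if it has a loop. Otherwise it is the pair consisting of its spin and the number of its edges that lead to occupied vertices. Let $\theta(\sigma)$ be the empirical distribution of types, and let $\theta^*$ be the law of the type under $\nu$. Let $Z_\eps(G)$ be the contribution to $Z_G$ from configurations with $\|\theta(\sigma)-\theta^*\|_1\le\eps$. Deleting vertices and rematching their half-edges, as in the next proof, is a device also used in \cite{DMSS}.

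\begin{proposition}\label{p:fail}
If $\phi<\Phi$, there are $\eps,\gamma>0$ such that $Z_\eps(G_n)\le e^{-\gamma n}Z_{G_n}$ with high probability.
\end{proposition}

\begin{proof}
Delete two uniformly chosen vertices of $G_{n+2}$, and match the freed half-edges uniformly. The result is distributed as $G_n$. Its independent sets are those independent sets of $G_{n+2}$ that avoid the deleted vertices and contain no new edge. The operation changes $\theta(\sigma)$ by $O(1/n)$.

Fix an independent set of $G_{n+2}$ whose type distribution is within $\eps+O(1/n)$ of $\theta^*$. Up to an error $O(\eps+1/n)$, both deleted vertices are unoccupied with probability $(1-\al)^2$, and then the number of occupied freed half-edges is Binomial$(2d,p)$. So the set survives with probability
\[
(1-\al)^2(1-p^2)^d+O(\eps+1/n)=e^{-2\Phi}+O(\eps+1/n).
\]
Hence
\[
\E[Z_\eps(G_n)\mid G_{n+2}]\le e^{-2\Phi+C(\eps+1/n)}Z_{\eps+C/n}(G_{n+2}).
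\]
Iterate this from $n'=n+2\lceil\eps n\rceil$ down to $n$. The tolerance stays $O(\eps)$ throughout, so
\[
\E[Z_\eps(G_n)\mid G_{n'}]\le e^{-(n'-n)(\Phi-C\eps)}Z_{G_{n'}} .
\]
With high probability, $\ln Z_{G_{n'}}=n'\phi+o(n)$ and $\ln Z_{G_n}=n\phi+o(n)$. By Markov's inequality, with high probability
\[
\ln Z_\eps(G_n)-\ln Z_{G_n}\le-(n'-n)(\Phi-\phi-C\eps)+o(n).
\]
Choose $\eps$ with $C\eps<\Phi-\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}(b)]
Suppose that convergence on average holds along a subsequence. Let $f$ be the indicator of a type, let $\bar f$ be its average over the vertices, and let $P$ be the transition operator of simple random walk. Then $\bar f$ is also the average of $P^kf$. So along the subsequence,
\[
\limsup\E|\bar f-\nu(f)|\le\nu\big(|P^kf(o)-\nu(f)|\big),
\]
where $o$ is the root of $T_d$. Covariances under $\nu$ decay with distance, and two independent $k$-step walks on $T_d$ typically end far apart. So the right side tends to $0$ as $k\to\infty$. Thus $\theta(\sigma)\to\theta^*$ in probability along the subsequence. Since $\phi<\Phi$, this contradicts Proposition~\ref{p:fail}.
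\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:graph}]
When $B_u(k)$ is a tree, the conditional probability in \eqref{e:graphrec} is a fixed function of the boundary spins. If $T_d$ has non-reconstruction, then $\la\le\la_\cond$ by Lemma~\ref{l:max}(a) below. Theorem~\ref{t:local}(a) then gives \eqref{e:graphrec}.

Conversely, assume \eqref{e:graphrec}, and let $\nu'$ be a subsequential local limit on average. It is an automorphism invariant Gibbs measure on $T_d$. By \eqref{e:graphrec} and backward martingale convergence, each vertex is occupied with probability $\al$ given the tail $\sigma$-algebra. Given the spins outside a large ball, the spins inside it form a tree-indexed Markov chain. This chain is determined by its one-vertex marginals, because adjacent vertices are never both occupied. As the ball grows these marginals tend to $\al$, so $\nu'=\nu$. Now \eqref{e:graphrec} says that $T_d$ has non-reconstruction.
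\end{proof}

\section{Technical lemmas about the variational problem}\label{s:tech}

\subsection{Maximizers and the cubic graph}
A law $\pi\in\mathcal P$ describes a noisy observation $X$ of a spin. Given $\xi$, the observation has law $(1+\xi x/p)\,\pi(dx)$. Its unconditional law is then $\pi$, and $\E[\xi\mid X]=X$. Given the spin $\xi$ of a parent, the observation of a child has law $(1-\xi x)\,\pi(dx)$.

Let $X^{(i)}$ be the posterior mean of $\xi$ given observations of $i$ children, and let $\pi^{(i)}\in\mathcal P$ be its law. In particular $X^{(1)}=-pX_1$. The joint density of the observations with respect to $\pi^{\otimes i}$ is $z_i=\bE\prod_{l\le i}(1-\xi X_l)$. It satisfies $z_{i+1}=z_i(1-X^{(i)}X_{i+1})$. Therefore
\begin{equation}\label{e:chain}
V(\pi)=\sum_{i=1}^{d-1}\Gamma(\pi^{(i)},\pi).
\end{equation}
Put $q=\E X^2$. Since $(1-X)(X+p)\ge0$, we have $q\le p$.

\begin{lemma}\label{l:max}
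\begin{enumerate}[(a)]
\item A maximizer $\pi$ of $\B$ satisfies $\pi^{(d-1)}=\pi$. Consequently non-reconstruction implies $\Delta=0$.
\item If $2dp^2e^{dq}\le1$ then $\B(\pi)\le0$.
\item If $(d-1)p^2>1$ then $\Delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functional $V$ is symmetric and multilinear in the laws of $X_1,\dots,X_d$. By the last step of \eqref{e:chain}, the derivative of $\B$ at $\pi$ in the direction $\pi'-\pi$ is $d\,\Gamma(\pi^{(d-1)}-\pi,\pi'-\pi)$. This is at most $0$ for $\pi'=\pi^{(d-1)}$, so all moments of $\pi$ and $\pi^{(d-1)}$ agree. By iteration, $\pi$ is the law of the posterior mean at the root of the $(d-1)$-ary tree given noisy observations at any depth. Under non-reconstruction this forces $q=0$.

(b) We have $\Lambda(z)\le z^2-z$ and $|\bE\xi^i|\le p$ for $i\ge2$. Hence
\[
V(\pi)\le\E z_d^2-1=\sum_{i\ge2}\binom di(\bE\xi^i)^2q^i\le\tfrac12(dpq)^2e^{dq}.
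\]
On the other hand, $\Gamma(\pi,\pi)\ge q^2/2$.

(c) Let $X$ be uniform on $\{\pm\eps\}$. A Taylor expansion gives $\B(\pi)=\frac d4\big((d-1)p^2-1\big)\eps^4+O(\eps^6)$.
\end{proof}

Now let $d=3$, and let $\pi$ be a maximizer. By \eqref{e:chain} and Lemma~\ref{l:max}(a),
\[
\Delta=\Gamma(\pi^{(1)},\pi)-\tfrac12\Gamma(\pi,\pi)=\sum_{i\ge2}\frac{\big((-p)^i-\frac12\big)(\E X^i)^2}{i(i-1)} .
\]
Every term is nonpositive when $p^2\le\frac12$. With Lemma~\ref{l:max}(c), this shows that $\Delta=0$ exactly when $p\le1/\sqrt2$. At $p=1/\sqrt2$ we have $\al=\sqrt2-1$ and $\la=14+10\sqrt2$. This proves Proposition~\ref{p:interval} and Theorem~\ref{t:cond} for $d=3$.

\subsection{Monotonicity}
By continuity, in deciding whether $\Delta>0$ we may assume that $X$ is bounded away from $1$. Put $t=1-\al$. Sample $X$ from $(1-x)\pi(dx)$, and define $\delta$ by $t\delta=X/(1-X)$. This is a bijection between such laws $\pi$ and the laws of bounded variables $\delta\ge-p$ with mean zero. We have $1-X=(1+t\delta)^{-1}$ and $1+pX=(1+\delta)/(1+t\delta)$. Changing measure in $V$ and $\Gamma$, the terms in $\E\Lambda(1+t\delta)$ cancel, and we get
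\begin{equation}\label{e:G}
\B(\pi)=G(t):=\E\Lambda(S_d)-\frac d2\,\E\Lambda(1+t\delta_1+t\delta_2),\qquad S_i=1-t+t\prod_{l\le i}(1+\delta_l).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:interval} for $d\ge4$]
The set $\{\Delta=0\}=\{\phi=\Phi\}$ is closed. It contains all small $\la$ by Lemma~\ref{l:max}(b). By Lemma~\ref{l:max}(c), all its points have $\al\le1/(1+\sqrt3)<0.37$. It remains to show that positivity of $\B$ persists as $\al$ increases within this range.

Keep the law of $\delta$ fixed, which is allowed because the constraint $\delta\ge-p$ weakens as $\al$ grows. We show that $G(t)/t$ is nonincreasing in $t$. Differentiating gives
\[
tG'(t)-G(t)=-\E\ln S_d+\frac d2\,\E\ln(1+t\delta_1+t\delta_2).
\]
Let $K(s)=-\E\ln(1+s\delta)$. Write $1+t\delta_1+t\delta_2=(1+t\delta_1)(1+t\delta_2)(1-X_1X_2)$, and note that $\E\ln(1-X_1X_2)\le-(\E X)^2\le0$. So the second term above is at most $-dK(t)$.

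Next, $S_{i+1}/S_i=1+s_i\delta_{i+1}$, where $s_i=1-\al/S_i\in(0,1)$. Thus $-\E\ln S_d=\sum_{i<d}\E K(s_i)$. Since $\E S_i=1$, we have $\E[(s_i-t)/(1-s_i)]=0$. It therefore suffices to prove that
\begin{equation}\label{e:tangent}
K(s)\le K(t)+\al K'(t)\,\frac{s-t}{1-s}\qquad(0\le s<1).
\end{equation}

We have $K'(r)=\E[r\delta^2/(1+r\delta)]$, and $(1+t\delta)/(1+r\delta)$ is monotone in $\delta\ge-p$. So $K'(r)$ is at least $K'(t)\,r/(1-pr)$ for $r\le t$, and at most this quantity for $r\ge t$. Hence \eqref{e:tangent} follows once we show that $\int_t^s\psi\le0$ for all $s\in[0,1)$, where
\[
\psi(r)=\frac r{1-pr}-\frac{\al^2}{(1-r)^2}.
\]
The sign of $\psi$ is that of the cubic $r(1-r)^2-\al^2(1-pr)$. This cubic is negative at $0$ and at $1$, has a root beyond $1$, and vanishes at $t$ with derivative $\al(p-2t)<0$. So on $[0,1)$ the function $\psi$ is positive on an interval $(r_0,t)$ and nonpositive elsewhere. Only $s=0$ needs to be checked. There we have
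\[
\int_0^t\psi\ge t^2\Big(\frac12+\frac\al3\Big)-\al t>0\qquad\text{for }\al<0.37. \qedhere
\]
\end{proof}

\subsection{Large degree}
Define the kernels
\begin{align*}
\mathcal K(u,v)&=\Lambda(u+v)-\Lambda(u)-\Lambda(v)=\int_0^\infty(1-e^{-ux})(1-e^{-vx})\frac{dx}{x^2},\\
\mathcal J(u,v)&=\Lambda(1+u+v)-\Lambda(1+u)-\Lambda(1+v)=\int_0^\infty(1-e^{-ux})(1-e^{-vx})\frac{e^{-x}dx}{x^2}.
\end{align*}
The integral forms can be checked by differentiating in $u$ and $v$. Let $f(u)=\mathcal K(1,u)$. We have $\mathcal K(u,u)=2u\ln2$, so $f(u)\le2\sqrt u$ by the Cauchy--Schwarz inequality. Also $f$ is increasing, $f(u)\le2+(\ln u)_+$, and direct substitution gives
\begin{equation}\label{e:fJ}
f(u(1+r))-f(u)=u\,\mathcal J(r,1/u).
\end{equation}

Write $1+\delta=(1-p)(1+R)$. Then $R$ is an arbitrary bounded nonnegative variable with mean $p/(1-p)$. Let $O_i=\la^{-1}\prod_{l\le i}(1+R_l)$ and $a(x)=\E[1-e^{-Rx}]$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ denote the inner product and norm of $L^2(e^{-x}x^{-2}dx)$, so that $\E\mathcal J(R_1,R_2)=\|a\|^2$.

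In \eqref{e:G} we have $S_d=\al(1+O_d)$ and $1+t\delta_1+t\delta_2=(1-2\al)(1+R_1+R_2)$. Moreover
\[
\al\,\E\Lambda(O_d)=-(1-\al)\ln\la+d(1-2\al)\,\E\Lambda(1+R).
\]
Using $\Phi=\ln(\la/\al)+\frac d2\ln(1-2\al)$, we arrive at the exact identity
\begin{equation}\label{e:cluster}
\B(\pi)+s(\al)=\al\,\E f(O_d)-\frac d2(1-2\al)\|a\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:cond} for large $d$]
Fix $\gamma>0$, and let $\al=\al_\FM-\gamma\al_\FM^2$ and $\ell=\ln(1/\al)$. We have $s(\al)=\al(\ell+1-d\al/2)+O(d\al^3+\al^2)$ and $s'(\al)=-\ln\la$. It follows that
\[
d\al=2\ell+2+o(1),\qquad \la=\frac{e^2+o(1)}\al,\qquad s(\al)=(e^2\gamma+o(1))\frac{\al\ell}\la .
\]
We show that $\Delta>0$ for large $d$ if $e^2\gamma<1+2\ln2$, and that $\Delta=0$ for large $d$ if $e^2\gamma>1+2\ln2$. Since $\al_\FM\sim2\ln d/d$, this and Proposition~\ref{p:interval} give the theorem. Constants $C$ are now independent of $d$.

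\emph{1) A test law.} Let $R=\la$ with probability $\eps=p/((1-p)\la)$, and $R=0$ otherwise. Then $d\eps\sim2\ell/\la\to0$. We have $f(1/\la)\sim\ell/\la$, $f(1)=2\ln2$ and $\mathcal J(\la,\la)\sim2\la\ln2$. Therefore
\[
\E f(O_d)\ge(1+4\ln2-o(1))\frac\ell\la,\qquad \frac d2\|a\|^2=(2\ln2+o(1))\frac{\al\ell}\la .
\]
By \eqref{e:cluster}, $\B(\pi)>0$ if $e^2\gamma<1+2\ln2$.

For the converse, suppose that $\B(\pi)>0$ for some $\pi$ along a sequence $d\to\infty$. Since $s(\al)>0$, \eqref{e:cluster} gives
\begin{equation}\label{e:pen}
\frac d2(1-2\al)\|a\|^2\le\al\,\E f(O_d).
\end{equation}

\emph{2) A rough bound.} Define $v$ by $d\,\E\ln(1+R)=2\ell v$, so that $0\le v\le1+o(1)$. The function $x\mapsto x$ has norm one, and its inner product with $a$ is $\E\ln(1+R)$. So $\|a\|\ge2\ell v/d$.

The variable $\ln O_d$ has mean $(2v-1+o(1))\ell$. Its variance is at most $d\,\E\ln^2(1+R)\le d\,\E R=O(\ell)$. Hence $\E f(O_d)\le((2v-1)_++o(1))\ell$. Now \eqref{e:pen} gives $v^2\le(2v-1)_++o(1)$, so the only possible limit points of $v$ are $0$ and $1$.

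If $v\to1$ along a subsequence, then $\E[\delta-\ln(1+\delta)]=o(p)$. In that case
\[
q=\E\frac{t^2\delta^2}{1+t\delta}\le C\,\E[\delta-\ln(1+\delta)]=o(p),
\]
so $dq=o(\ell)$, and Lemma~\ref{l:max}(b) gives $\B(\pi)\le0$. This is a contradiction. Therefore $v\to0$ and $\E f(O_d)=o(\ell)$.

\emph{3) Bootstrapping.} Let
\[
h=d\big(\E\sqrt{1+R}-1\big)=\frac d{2\sqrt\pi}\int_0^\infty a(x)\,e^{-x}x^{-3/2}dx .
\]
For $x_0\le\frac12$, use $a(x)\le x\,\E R$ below $x_0$ and the Cauchy--Schwarz inequality above $x_0$. With \eqref{e:pen} this gives
\[
h\le C\ell\sqrt{x_0}+C\sqrt{\ell\,\E f(O_d)\ln(1/x_0)} .
\]
Taking $x_0$ to be a small constant shows that $h=o(\ell)$. Then $\E f(O_d)\le2\la^{-1/2}e^h=\al^{1/2-o(1)}$. Taking $x_0=\al$ now shows that $h=o(1)$.

\emph{4) The sharp bound.} Let $b_i(x)=\E[O_i(1-e^{-x/O_i})]$. By \eqref{e:fJ},
\[
\E f(O_d)=f(1/\la)+\sum_{i<d}(a,b_i).
\]
By Minkowski's inequality and $\mathcal J\le\mathcal K$,
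\[
\|b_i\|\le\sqrt{2\ln2}\;\E\sqrt{O_i}\le\beta:=e^h\sqrt{2\ln2/\la}.
\]
Insert this in \eqref{e:cluster} and maximize over $\|a\|$. We obtain
\[
s(\al)<\al f(1/\la)+\frac{d\al^2\beta^2}{2(1-2\al)}=(1+2\ln2+o(1))\frac{\al\ell}\la .
\]
Hence $e^2\gamma\le1+2\ln2$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} 68 (2003).

\bibitem{BKZZ} J. Barbier, F. Krzakala, L. Zdeborov\'a and P. Zhang, The hard-core model on random graphs revisited, arXiv:1306.4121.

\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} 41 (2013).

\bibitem{BST} N. Bhatnagar, A. Sly and P. Tetali, Decay of correlations for the hardcore model on the $d$-regular random graph, \emph{Electron. J. Probab.} 21 (2016), no.~9; arXiv:1405.6160.

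\bibitem{BW} G. Brightwell and P. Winkler, A second threshold for the hard-core model on a Bethe lattice, \emph{Random Structures Algorithms} 24 (2004).

\bibitem{BS} L. Budzynski and G. Semerjian, The asymptotics of the clustering transition for random constraint satisfaction problems, arXiv:1911.09377.

\bibitem{CWZ} Z. Chen, C. Wang and X. Zhang, Zero-freeness for random regular graphs up to the replica symmetry breaking threshold, arXiv:2610.40510.

\bibitem{CHLMPP} A. Coja-Oghlan, M. Hahn-Klimroth, P. Loick, N. M\"uller, K. Panagiotou and M. Pasch, Inference and mutual information on random factor graphs, arXiv:2007.07494.

\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, \emph{Adv. Math.} 333 (2018).

\bibitem{DMSS} A. Dembo, A. Montanari, A. Sly and N. Sun, The replica symmetric solution for Potts models on $d$-regular graphs, arXiv:1207.5500.

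\bibitem{DSS} J. Ding, A. Sly and N. Sun, Maximum independent sets on random regular graphs, \emph{Acta Math.} 217 (2016), 263--340.

\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).

\bibitem{MMS} A. Montanari, E. Mossel and A. Sly, The weak limit of Ising models on locally tree-like graphs, \emph{Probab. Theory Related Fields} 152 (2012).

\bibitem{Mos} E. Mossel, Reconstruction on trees: beating the second eigenvalue, \emph{Ann. Appl. Probab.} 11 (2001).

\bibitem{Sal} J. Salez, The interpolation method for random graphs with prescribed degrees, \emph{Combin. Probab. Comput.} 25 (2016); arXiv:1404.6647.

\bibitem{Shr} C. Shriver, Typical sofic entropy and local limits for free group shift systems, arXiv:2308.08041.

\bibitem{Sly} A. Sly, Reconstruction of random colourings, \emph{Comm. Math. Phys.} 288 (2009).

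\bibitem{SZ} A. Sly and Y. Zhang, Reconstruction of colourings without freezing, preprint (2016).

\bibitem{WYYZ} C. Wang, Y. Yin, Y. Yu and Y. Zhang, Single-variable connectivity in random $k$-SAT, arXiv:2611.05981.

\end{thebibliography}

\end{document}
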